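\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\G}{\mathbf{\Gamma}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ag}{\mathfrak{a}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Lf}{\mathcal{L}}
\newcommand{\Lb}{\overline{\mathcal{L}}}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\AV}{\mathrm{AV}}
\newcommand{\WC}{\mathrm{WC}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
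\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\begin{document}

\title{Supports of representations of symplectic reflection algebras associated to wreath products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main result}

We compute the filtration by supports on the Grothendieck group of the symplectic reflection algebra $H_{1,k,c}(\G_N)$, for every nontrivial finite $\Gamma\subset SL(2,\C)$, every rank $N$ and all values of $(k,c)$. The answer is a branching rule for the basic representation of the affine Lie algebra attached to $\Gamma$. This settles the main conjecture of Etingof's paper \cite{E}.

The lowest step of the filtration is spanned by the finite dimensional modules. Etingof and Montarani (\cite{EM}, \cite{M}) constructed such modules by deforming from $k=0$, along hyperplanes attached to rectangular Young diagrams. Etingof later interpreted these hyperplanes as roots of a Lie algebra $\ag$, and predicted all the steps of the filtration in terms of $\ag$. For cyclic $\Gamma$, Shan and Vasserot \cite{SV} proved a version of this prediction for category $\mathcal O$, which has no counterpart for the other groups. For arbitrary $\Gamma$, Bezrukavnikov and Losev \cite{BL} proved it for the lowest step. To our knowledge the higher steps have remained open.

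We use the functors of \cite{BL}, together with their idea of following a module across a sequence of walls. The higher steps raise two further difficulties. First, the modules involved are not holonomic and need not have finite length. We control their classes by a twisted Chern character and by a d\'evissage with Harish-Chandra bimodules. Second, for rational $k$ there are modules supported on diagonals, and these do not come from smaller rank. We compute their classes on the Hilbert scheme, and match the result with the imaginary roots of $\ag$.

\subsection{Symplectic reflection algebras of wreath product type}

Put $V=(\C^2)^{\oplus N}$ and $\G_N=S_N\ltimes\Gamma^N$, and let $x,y$ be a symplectic basis of $(\C^2,\omega)$. For $k\in\C$ and a class function $c$ on $\Gamma\setminus\{1\}$, the algebra $H=H_{1,k,c}(\G_N)$ of \cite{EG} is generated by $\G_N\sharp TV$ subject to
$$[x_a,y_a]=1+\frac k2\sum_{b\ne a}\sum_{\gamma\in\Gamma}s_{ab}\gamma_a\gamma_b^{-1}+\sum_{\gamma\neq1}c_\gamma\gamma_a,$$
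$$[u_a,v_b]=-\frac k2\sum_{\gamma\in\Gamma}\omega(\gamma u,v)s_{ab}\gamma_a\gamma_b^{-1}\qquad(a\ne b,\ u,v\in\C^2).$$
Set $\kappa=-k/2$; this is the parameter called $k$ in \cite{E}. We call $\kappa$ \emph{fractional} if it is rational with denominator $m\geq2$.

Modules are finitely generated, and $K$ denotes the complexified Grothendieck group. Since $\gr H=\G_N\sharp SV$, the space $K(H)$ is the space of class functions on $\G_N$.

Let $Y_N=V/\G_N=\Sym^N(\C^2/\Gamma)$. Adding a point at the origin embeds $Y_N$ in $Y_{N+1}$, and we write $Y$ for the union. A symplectic leaf is labelled by the partition $\nu$ formed by the multiplicities of the nonzero points. For a module $M$, let $\Supp\,M\subset Y$ be the support of $\gr M$. The \emph{annihilator variety} of $M$ is $\AV(M)=\Supp(H/\Ann\,M)$.

Let $\Lf_{i,j}$ be the leaf with $\nu=(m^j,1^i)$. It has dimension $2(i+j)$. If $\kappa$ is not fractional we allow only $j=0$, and $m$ plays no role. Every annihilator variety is a union of closures of these leaves (Section \ref{typeA}). We have $\Lf_{i',j'}\subset\Lb_{i,j}$ if and only if
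$$i'\le i\quad\text{and}\quad i'+mj'\le i+mj,$$
and we then write $(i',j')\preceq(i,j)$. Let $F_{i,j}\subset K(H)$ be spanned by the modules with $\AV(M)\subset\Lb_{i,j}$, and let $F_d$ be spanned by those with $\dim\AV(M)\le2d$.

\subsection{The Lie algebra $\ag$}

Let $\g\supset\h$ be the simple Lie algebra attached to $\Gamma$ by the McKay correspondence, with its Cartan subalgebra. Let $\hat\g\supset\hat\h$ be the affine Lie algebra, including the derivation. Its simple roots $\alpha_s$ correspond to the irreducible characters $\chi_s$ of $\Gamma$, with $\chi_0=1$. Let $\delta$ be the minimal imaginary root and $\omega_0$ the basic weight, with $(\omega_0,\omega_0)=0$.

The affinization of $\g\oplus\C\mathbf 1$ acts on $\V=\V_0\otimes\mathcal F$, where $\V_0$ is the basic representation and $\mathcal F$ is the Fock space of the extra summand. We write $x(r)$ for $x\otimes t^r$. For a weight $\mu$ of $\V$ put $n(\mu)=-(\mu,\mu)/2$. Then $\mu$ is conjugate to $\omega_0-n(\mu)\delta$, and $\dim\V[\mu]=\mathsf p(n(\mu))$. Here $\mathsf p(n)$ is the number of irreducible representations of $\G_n$, and $\mathsf p(n)=0$ for $n<0$.

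Define a linear form $\zeta$ on the root lattice by
\begin{equation}\label{zeta}
\zeta(\alpha_s)=\frac1{|\Gamma|}\Big(\chi_s(1)+\sum_{\gamma\ne1}c_\gamma\chi_s(\gamma)\Big)\quad(s\ne0),\qquad\zeta(\delta)=\kappa.
\end{equation}
A real root $\beta$ is \emph{integral} if $\zeta(\beta)\in\Z$. Let $\ag'$ be generated by the root vectors $e_\beta$ of the integral real roots. If $\kappa$ is not fractional, put $\ag=\ag'+\hat\h$. If $\kappa$ is fractional, let $\mathfrak z\subset\h\oplus\C\mathbf1$ be the orthogonal complement of the finite parts of the integral real roots, and put
$$\ag=\ag'+\hat\h+\sum_{r\ne0}\mathfrak z(mr).$$
The last summand commutes with $\ag'$, and $\ag$ contains $x(mr)$ for all $x\in\h\oplus\C\mathbf 1$ and $r\ne0$.

Since $\V$ is unitary, it is a direct sum of irreducible highest weight $\ag$-modules $L_\eta$. For fractional $\kappa$, the module $L_\eta$ is the tensor product of an irreducible $(\ag'+\hat\h)$-module and a polynomial ring in the $\mathfrak z(-mr)$, $r>0$. Give $\mathfrak z(-mr)$ degree $r$, and let $L_\eta^j$ be the part of degree $j$. For other $\kappa$ put $L_\eta^0=L_\eta$. Then
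$$\V=\bigoplus_{i,j}\V_{i,j},\qquad\V_{i,j}=\bigoplus_{(\eta,\eta)=-2i}L_\eta^j\otimes\Hom_\ag(L_\eta,\V).$$

\subsection{The main result}

\begin{thm}\label{main}
Let $\Gamma\neq1$, $N$ and $(k,c)$ be arbitrary, and put $\mu=\omega_0-N\delta$.

(i) There is an isomorphism $\Ch:K(H)\to\V[\mu]$ such that, for all $(i,j)$,
$$\Ch(F_{i,j})=\bigoplus_{(i',j')\preceq(i,j)}\V_{i',j'}[\mu].$$

(ii) The graded pieces of the two filtrations are
$$\gr_{i,j}K(H)\cong\V_{i,j}[\mu],\qquad F_d/F_{d-1}\cong\bigoplus_{i+j=d}\V_{i,j}[\mu].$$
\end{thm}

Part (ii) is the description conjectured in \cite[\S6]{E}, and its case $i=j=0$ is the one proved in \cite{BL}. For fractional $\kappa$, the conjecture has to be read with the Heisenberg algebra of the whole space $\mathfrak z$. This space is $\C\mathbf 1$ when the finite parts of the integral roots span $\h$, but in general the operators $\mathbf 1(mr)$ do not suffice. For example, if $N=m$ and $c$ is very general, then $\dim F_{0,1}=\dim\h+1$.

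At a very general point of a hyperplane of \cite{EM}, rectangles govern the whole filtration.

\begin{coro}
Suppose that $\kappa$ is irrational and that the only integral roots are $\pm(\alpha+r\delta)$, with $\alpha$ a root of $\g$ and $r\ge0$. Then $F_i/F_{i-1}=0$ unless $N-i=l(l+r)$ for an integer $l\geq0$. In that case
$$\dim F_i/F_{i-1}=\mathsf p(i)-\mathsf p(i-2l-r-1).$$
\end{coro}

Indeed, here $\ag'=\mathfrak{sl}_2$ and $n(\mu+l(\alpha+r\delta))=N-l(l+r)$.

Section \ref{tools} states the known results that we use, and Section \ref{proof} proves Theorem \ref{main}.

\section{Main tools for the proof of Theorem \ref{main}}\label{tools}

From now on $\zeta$ is any linear form on the root lattice. By (\ref{zeta}) it always comes from some pair $(k,c)$.

\subsection{Quiver varieties and their quantizations}\label{quiver}

Let $\mu=\omega_0-\sum v_s\alpha_s$ be a weight of $\V$, and let $\theta$ be a real linear form that vanishes on no root. Let $X^\theta_\mu$ be the Nakajima variety of the McKay quiver with dimension vector $v$, stability $\theta$, and one dimensional framing at the vertex $0$. Semisimplification gives a map $X_\mu^\theta\to Y$, which is a symplectic resolution of $Y_{n(\mu)}$.

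Varying the value of the moment map identifies the spaces $H^*(X^\theta_\mu,\C)$ for different $\theta$. This identification is induced by a Lagrangian correspondence over $Y$, and it preserves the Chern classes of the tautological bundles $\mathcal V_s$. We denote the common space by $\M[\mu]$. The Hecke correspondences for dominant $\theta$ define Chevalley generators $e_s,f_s$ which make $\M=\bigoplus\M[\mu]$ an integrable $\hat\g$-module \cite{N1}. For a linear form $\xi$, let $D_\xi$ be the cup product with $\sum\xi(\alpha_s)c_1(\mathcal V_s)$.

Fix real linear forms $h_0,\xi_0$ such that $h_0(\delta)=0$, $h_0$ vanishes on no real root, and $\xi_0(\delta)=1$. Put $\theta_\pm=\pm h_0+\epsilon\xi_0$, with $\epsilon>0$ small and generic. For $\mu=\omega_0-n\delta$ we have $X_\mu^{\theta_+}=\Hilb^n\Sigma$, where $\Sigma$ is the minimal resolution of $\C^2/\Gamma$. More generally, over the line of moment map values $zh_0$ one gets the Hilbert schemes of a family of smooth surfaces $\Sigma_z$, which are affine for $z\ne0$. The bundles $\mathcal V_s$ are the tautological bundles induced from $\Sigma$ (\cite{Ku}, \cite{N3}).

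Let $\Cat^\theta_\mu(\zeta)$ be the category of coherent modules over the quantization of $X_\mu^\theta$ obtained by Hamiltonian reduction with parameter $\zeta$, in the conventions of \cite{BL}. Its period is congruent to $\zeta+\frac12(\mu,\cdot)$ modulo integral forms. Tensoring with quantized line bundles shows that the category depends only on $\zeta$ modulo integral forms. After a large integral shift in the direction of $\theta$, taking global sections identifies it with the category of modules over a filtered algebra of finite global dimension \cite{BPW}. We define $\Supp$ and $\AV$ on $\Cat^\theta_\mu(\zeta)$ by means of such an algebra.

\begin{thm}[\cite{EGGO}, \cite{L2}, \cite{GL}, \cite{L4}]\label{procesi}
Let $\mu=\omega_0-N\delta$, and let $\zeta$ be given by (\ref{zeta}). A quantized Procesi bundle, defined in a family over all parameters, gives an equivalence $D^b(H)\cong D^b(\Cat^\theta_\mu(\zeta))$ that preserves $\Supp$.
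\end{thm}

The summands of the Procesi bundle form a basis of $K(X^\theta_\mu)$, and the Chern character $K(X^\theta_\mu)\to\M[\mu]$ is bijective \cite{N2}. Hence $M\mapsto\mathrm{ch}(\gr M)$ is an isomorphism $K(\Cat^\theta_\mu(\zeta))\to\M[\mu]$.

\subsection{Wall-crossing and Hecke functors}

Let $\sigma_s$ be the simple reflections of the affine Weyl group. Homology of complexes is indexed so that right exact functors have homology in degrees $\geq0$.

\begin{thm}[\cite{BL}; see also \cite{BPW}, \cite{We}, \cite{L3}]\label{functors}
\ 

(i) There are right $t$-exact equivalences $\WC_{\theta\to\theta'}:D^b(\Cat^\theta_\mu(\zeta))\to D^b(\Cat^{\theta'}_\mu(\zeta))$. On global sections, $\WC$ is the derived tensor product with a Harish-Chandra bimodule. The restriction of this bimodule to a slice is the wall-crossing bimodule of the slice, and its characteristic cycle induces the identity of $\M[\mu]$. These functors compose as expected along any path that crosses no root hyperplane twice.

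(ii) Each element $w$ of the affine Weyl group gives an isomorphism $X^\theta_\mu\cong X^{w\theta}_{w\mu}$ over $Y$, which takes $D_\xi$ to $D_{w\xi}$. It lifts to an equivalence $\Cat^\theta_\mu(\zeta)\cong\Cat^{w\theta}_{w\mu}(w\zeta)$ compatible with wall-crossing.

(iii) Let $\mu=\omega_0-n\delta$ with $n\ge1$. If $M$ has finite dimensional global sections, then $\WC_{\theta\to-\theta}M$ has no homology in degrees $<n$. For every module $M$, the complex $\WC_{\theta_-\to-\theta_+}M$ has no homology in degrees $\ge n$.

(iv) Let $\theta$ be dominant. If $\zeta(\alpha_s)\notin\Z$, then $\WC_{\theta\to\sigma_s\theta}$ is $t$-exact. If $\zeta(\alpha_s)\in\Z$, there are functors $E_s,F_s$ between the derived categories of weights $\mu$ and $\mu+\alpha_s$, biadjoint up to shift. Their kernels are supported on the Hecke correspondence with multiplicity one. The functor $\sigma_s\circ\WC_{\theta\to\sigma_s\theta}$ is the Rickard complex formed from $E_s$ and $F_s$.
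\end{thm}

We also need the construction of the functors in (iv) when $\zeta(\alpha_s)\in\Z$. Put $d=2v_s+(\mu,\alpha_s)$, and let $A_v$ be the algebra of differential operators on the Grassmannian $\mathrm{Gr}(v,d)$. Reduction in stages presents $\Cat^\theta_\mu(\zeta)$ as a Serre quotient of a category of twisted equivariant modules over $A_{v_s}\otimes\mathscr D(R)$. The vector space $R$ and the group acting do not depend on $v_s$. The functors $E_s,F_s$ are induced by tensoring with complexes of Harish-Chandra bimodules over the algebras $A_v$. The functor $\sigma_s\circ\WC$ is induced by the derived tensor product with a single such bimodule. All these bimodules come from the one-vertex quiver, where $E,F$ define, up to signs, the $\mathfrak{sl}_2$-module $\bigoplus_vK(A_v)=(\C^2)^{\otimes d}$.

Apply (i) and (iv) with $\zeta$ integral and take characteristic cycles. It follows that the isomorphism in (ii) acts on $\M$ as a lift $\bar w$ of $w$ to the Kac--Moody group, up to a sign on each weight space. Such signs will not matter.

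\subsection{Harish-Chandra bimodules and slices}\label{slices}

Let $A$ be a symplectic reflection algebra, or the algebra of global sections of a quantized quiver variety. A symplectic leaf $\Lf$ determines a slice algebra $\underline A$ of the same kind. We write $\partial\Lf=\Lb\setminus\Lf$. For a symplectic reflection algebra of a group $G$, the slice algebra is that of the stabilizer $P$ of a point over $\Lf$, and we put $\Xi=N_G(P)/P$.

\begin{thm}[\cite{L1}, \cite{BL}, \cite{L4}]\label{restr}
\ 

(i) The left and right annihilator varieties of a Harish-Chandra bimodule $B$ are both equal to $\Supp\,B$. For a prime ideal $J$, the variety $\Supp(A/J)$ is the closure of one leaf.

(ii) There is an exact functor $B\mapsto B_\dagger$ to Harish-Chandra bimodules over $\underline A$, with $A_\dagger=\underline A$. It commutes with $\otimes$, $\Hom$ and $\Tor$, and $\gr B_\dagger$ is the restriction of $\gr B$ to the slice. In particular, if $\Supp\,B\subset\Lb$, then $B_\dagger$ is finite dimensional, and it vanishes exactly when $\Supp\,B\subset\partial\Lf$.

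(iii) For a symplectic reflection algebra, $B\mapsto B_\dagger$ is a tensor functor to $\Xi$-equivariant bimodules. It identifies the bimodules supported on $\Lb$, modulo those supported on $\partial\Lf$, with a full subcategory closed under subquotients. On bimodules supported on $\Lb$ it has a right adjoint $B'\mapsto B'^\dagger$. The adjoint also exists over an affine space of parameters, for $B'$ finite over the ring of parameters.
\end{thm}

The isomorphism for $\Tor$ in (ii) comes from the flatness of completion along $\Lf$. It is natural with respect to isomorphisms of the completed algebras, so it respects the $\Xi$-actions in (iii).

\subsection{Rational Cherednik algebras of type $A$}\label{typeA}

Let $H_\kappa(S_d)$ be the rational Cherednik algebra of the reflection representation of $S_d$. The slice algebra of $H_{1,k,c}(\G_n)$ at the leaf labelled by $\nu$ is
$$H_{1,k,c}(\G_{n-|\nu|})\otimes\bigotimes_aH_\kappa(S_{\nu_a}).$$
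For a partition $\rho$, let $m\|\rho\|$ be the sum of the parts of $\rho$ that are divisible by $m$.

\begin{thm}\label{cher}
(i) (\cite{BEG}) For $d\ge2$, the algebra $H_\kappa(S_d)$ has a nonzero finite dimensional module only if $\kappa$ is fractional and $d=m$. In that case every such module is a multiple of one simple module $U$, whose character at an $m$-cycle is $\pm1$.

(ii) (\cite{Wi}, \cite{SV}, \cite{EGL}) Let $\kappa$ be fractional. Identify $K(\mathcal O)$ with symmetric functions of degree $d$ by sending standard modules to Schur functions. The modules supported on the closure of the stratum with stabilizer $S_m^j$ span the same subspace as the power sums $p_\rho$ with $\|\rho\|\ge j$.
\end{thm}

Part (i) and Theorem \ref{restr} show that annihilator varieties are unions of the $\Lb_{i,j}$. They also show that every module has a finite filtration whose quotients have irreducible annihilator varieties.

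By the Koszul resolution, the standard module with lowest weight $\tau$ has class $g\mapsto\tau(g)\det(1-g)$ in $K(H_\kappa(S_d))$. So the classes of modules in $\mathcal O$ span the \emph{Coxeter line}, which consists of the class functions supported on $d$-cycles. The class of such a module is proportional to its coefficient of $p_d$. Hence (ii) has two consequences.
\begin{itemize}
\item[(A)] If $m\nmid d$, a module in $\mathcal O$ with nonzero annihilator has class zero.
\item[(B)] If $m\mid d$, some module in $\mathcal O$ with annihilator variety $\Lb_{0,d/m}$ has nonzero class.
\end{itemize}

\subsection{A Riemann--Roch theorem}

\begin{thm}[\cite{BNT}; see also \cite{BG}]\label{rr}
Let $\mathcal A$ be a filtered quantization of a conical symplectic resolution $X$ of dimension $2d$. There is a class $c(\mathcal A)\in H^2(X,\C)$ such that, for every coherent module $M$ with support $\Lambda\subset X$, the class
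$$\mathrm{ch}_\Lambda(\gr M)\sqrt{\mathrm{td}(X)}\,e^{c(\mathcal A)}\in H^*_\Lambda(X,\C)$$
vanishes in degrees $>2d$. The class $c(\mathcal A)$ is additive under products, and $c(\mathcal A^{op})=-c(\mathcal A)$.
\end{thm}

Up to sign, $c(\mathcal A)$ is the characteristic class of $\mathcal A$. The theorem of \cite{BNT} identifies the displayed class with the trace density of the Chern character of $M$. That Chern character lies in negative cyclic homology, where the trace density takes values in degrees $\le2d$.

We define $\Ch(M)=\mathrm{ch}(\gr M)\sqrt{\mathrm{td}(X)}\,e^{c(\mathcal A)}\in H^*(X,\C)$. This is an isomorphism $K(\Cat^\theta_\mu(\zeta))\to\M[\mu]$.

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{The action of $\ag'$ on the filtration}

\begin{lem}\label{compat}
Let $\Phi$ be one of the functors of Theorem \ref{functors}, the tensor product with a quantized line bundle, or the derived tensor product with a Harish-Chandra bimodule.

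(i) Under $\Ch$, the functor $\Phi$ acts by convolution with the characteristic cycle of its kernel.

(ii) $\AV(H^p\Phi M)\subset\AV(M)$ for all modules $M$ and all $p$. This also holds for the equivalence of Theorem \ref{procesi}, and for the inverses of the equivalences in Theorems \ref{procesi} and \ref{functors}.
\end{lem}

\begin{proof}
(i) The kernel is supported on $X'\times_YX$. Since symplectic resolutions are semismall, this has at most half the dimension of $X'\times X$. So the class of Theorem \ref{rr} for the kernel vanishes below the middle degree as well as above it, and it equals the characteristic cycle. Now apply the Grothendieck--Riemann--Roch formula.

(ii) Each of these functors $\Phi:D^b(A)\to D^b(A')$ has a left adjoint $\Psi$ and does not enlarge $\Supp$. We have $H^p\Phi M=\Hom(\Psi A',M[p])$, and this vanishes for $p$ above a bound independent of $M$.

Let $I=\Ann\,M$. The same formula shows that the bimodule $B_p=H^p\Phi(A/I)$ is finitely generated on the right. Hence $A'/\Ann\,B_p$ embeds in a finite sum of copies of $B_p$, and
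$$\AV(B_p)=\Supp\,B_p\subset\Supp(A/I).$$
For any $A/I$-module $M$, choose an exact sequence $0\to M_1\to(A/I)^a\to M\to0$. It gives an exact sequence $B_p^a\to H^p\Phi M\to H^{p+1}\Phi M_1$. Descending induction on $p$ now shows that $\AV(H^p\Phi M)\subset\Supp(A/I)$.
\end{proof}

In particular, $\Ch$ and $\AV$ do not depend on the integral shift of the parameter. Let $\F_{i,j}[\mu]\subset\M[\mu]$ be spanned by the $\Ch(M)$ with $M\in\Cat_\mu^\theta(\zeta)$ and $\AV(M)\subset\Lb_{i,j}$, and put $\F_{i,j}=\F_{i,j}(\zeta)=\bigoplus_\mu\F_{i,j}[\mu]$. By the lemma, this space does not depend on $\theta$, and
\begin{equation}\label{transport}
\F_{i,j}[\omega_0-N\delta]=\Ch(F_{i,j}),\qquad\bar w\,\F_{i,j}(\zeta)=\F_{i,j}(w\zeta).
\end{equation}
It is stable under $e_s,f_s$ when $\zeta(\alpha_s)\in\Z$. Every real root is conjugate to a simple root, so $\F_{i,j}$ \emph{is an $\ag'$-submodule of} $\M$. We write $\F^-_{i,j}$ for the sum of the $\F_{i',j'}$ with $(i',j')\prec(i,j)$.

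\subsection{Tensor products modulo smaller supports}

Let $A$ and $\Lf$ be as in Section \ref{slices}. Call a module \emph{negligible} if its annihilator variety lies in $\partial\Lf$.

\begin{lem}\label{devis}
Assume that $\underline A$ has exactly one proper ideal of finite codimension. Let $I\subset A$ be an ideal with $\Supp(A/I)=\Lb$.

(i) If $\AV(M)\subset\Lb$, then $IM$ is negligible.

(ii) If $T$ is a Harish-Chandra $(A',A)$-bimodule with $TI=0$, and $IM=0$, then $\Tor^{A/I}_p(T,M)$ is negligible for $p>0$.

(iii) Let $B$ be a bounded complex of bimodules with Harish-Chandra homology, and put $T_q=H_q(B\otimes^L_AA/I)$. If $IM=0$, then $H_q(B\otimes_A^LM)\cong T_q\otimes_AM$ modulo negligible modules.
\end{lem}

\begin{proof}
(i) Let $J=\Ann\,M$. Then $J_\dagger$ has finite codimension, so it contains $I_\dagger$. Hence $I/(I\cap J)$ is supported on $\partial\Lf$, and its left annihilator kills $IM$.

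(ii) The algebra $(A/I)_\dagger$ is a matrix algebra. So the map
$$T\otimes_A\Hom_{A^{op}}(T,A/I)\to\End_{A^{op}}(T)$$
becomes bijective on the slice, and its cokernel is killed by an ideal $I'$ with $\Supp(A'/I')\subset\partial\Lf$. Each element of $I'$ acts on $T$ by a map that factors through a free right $A/I$-module. It therefore kills the higher $\Tor$ groups.

(iii) Apply (ii) to the spectral sequence $\Tor_p^{A/I}(T_q,M)\Rightarrow H_{p+q}(B\otimes^L_AM)$.
\end{proof}

This proof is functorial in $M$ and does not use that $M$ is finitely generated over $A$. So the lemma also applies to equivariant modules over $A\otimes\mathscr D(R)$, with annihilators taken in $A$.

\subsection{Leaves with a point at the origin}

\begin{lem}\label{wall}
Let $\theta,\theta'$ be positive on $\delta$ and separated by a single hyperplane $\beta^\perp$. Choose the sign of the real root $\beta$ so that $(\mu,\beta)\ge0$. Let $M\in\Cat^\theta_\mu(\zeta)$ and $q>0$. If $\beta$ is not integral, then $H_q(\WC_{\theta\to\theta'}M)=0$. If $\beta$ is integral, then
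$$\Ch\,H_q(\WC_{\theta\to\theta'}M)\in e_{-\beta}\M[\mu+\beta].$$
\end{lem}

\begin{proof}
By Theorem \ref{functors} (ii) we may assume that $\theta$ is dominant and $\beta=\pm\alpha_s$. The first claim is then contained in part (iv) of that theorem.

Suppose that $\beta$ is integral. By Lemma \ref{devis} (ii) with $I=0$, the module $H_q(\sigma_s\WC\,M)$ comes from an equivariant $A_v\otimes\mathscr D(R)$-module $M'$ that is killed by a nonzero ideal of $A_v$. It suffices to prove that $[M']$ lies in the image of $F_sE_s$ if $2v\le d$, and in the image of $E_sF_s$ if $2v\ge d$. The two cases are symmetric, so let $2v\le d$.

The algebra $A_v$ quantizes the variety of square-zero $d\times d$ matrices of rank at most $v$. Its leaves are the orbits $O_0,\dots,O_v$, indexed by rank. The slice algebras are algebras of twisted differential operators on Grassmannians, so each has at most one proper ideal of finite codimension. In type $A$, a simple Harish-Chandra bimodule with regular integral central character is determined by its two annihilators \cite{J}. Consequently, if $\Supp(A_v/I)=\overline O_u$, then $A_v/I$ is the only simple object among the bimodules supported on $\overline O_u$, modulo those supported on $\partial O_u$.

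Filter the Grothendieck group of equivariant $A_v\otimes\mathscr D(R)$-modules by annihilator varieties in $\overline O_v$. By Lemma \ref{devis}, the functor $F_sE_s$ acts on the $u$-th quotient by a scalar $b_u$, which depends only on $(u,v,d)$. We have $b_v=0$ by Lemma \ref{compat} (ii), because $F_sE_s$ passes through $A_{v-1}$.

The same scalars occur for $K(A_v)$. This is a weight space of $(\C^2)^{\otimes d}$ on which $fe$ has $v+1$ distinct eigenvalues. So $b_0,\dots,b_v$ are distinct, and $b_u\ne0$ for $u<v$. Finally $\prod_{u<v}(F_sE_s-b_u)[M']=0$, which shows that $[M']$ is in the image of $F_sE_s$.
\end{proof}

\begin{prop}\label{origin}
If $i+mj<n(\mu)$, then
$$\F_{i,j}[\mu]\subset\F^-_{i,j}[\mu]+\sum_\beta e_{-\beta}\F_{i,j}[\mu+\beta],$$
where $\beta$ runs over the integral real roots with $(\mu,\beta)\ge0$.
\end{prop}

\begin{proof}
By (\ref{transport}) we may take $\mu=\omega_0-n\delta$. Put $\Lf=\Lf_{i,j}$, and let $M\in\Cat_\mu^{\theta_+}(\zeta)$ satisfy $\AV(M)\subset\Lb$. We claim that
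\begin{equation}\label{dies}
\AV\big(H_0(\WC_{\theta_+\to\theta_-}M)\big)\subset\partial\Lf.
\end{equation}

First let $\Lf$ be the origin, where we argue as in \cite{BL}. Put $C=\WC_{\theta_+\to\theta_-}M$, and apply $\WC_{\theta_-\to-\theta_+}$ to the truncation map $C\to H_0C$. By Theorem \ref{functors} (iii), the source of the resulting map has homology only in degrees $\geq n$, and its target only in degrees $<n$. So the map is zero, and $H_0C=0$.

In general, let $B$ be the bimodule giving $\WC_{\theta_+\to\theta_-}$, and let $I=\Ann\,M$. The slice to $\Lf$ has as a factor the quiver variety of weight $\omega_0-n_0\delta$, where $n_0=n-i-mj>0$. The stabilities on this factor are again $\theta_\pm$. By the case just treated, the corresponding tensor factor of $B_\dagger$ kills all finite dimensional modules. Hence
$$(B/BI)_\dagger=B_\dagger\otimes_{\underline A}(A/I)_\dagger=0.$$
The left annihilator of $B/BI$ kills $B\otimes_AM$, and (\ref{dies}) follows.

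Now join $\theta_+$ to $\theta_-$ by a generic segment. It crosses finitely many hyperplanes, all real. Put $M_0=M$, and let $M_a$ be the zeroth homology of the $a$-th wall-crossing applied to $M_{a-1}$. By right exactness, the last of these modules is the one in (\ref{dies}), so its class lies in $\F^-_{i,j}$.

The difference $\Ch\,M_{a-1}-\Ch\,M_a$ is the alternating sum of the classes of the higher homologies. By Lemmas \ref{compat} and \ref{wall}, it is zero or lies in $\F_{i,j}\cap e_{-\beta}\M[\mu+\beta]$ for one of our roots $\beta$. This intersection equals $e_{-\beta}\F_{i,j}[\mu+\beta]$, because $\F_{i,j}$ is a direct summand of $\M$ for the copy of $\mathfrak{sl}_2$ attached to $\beta$.
\end{proof}

\subsection{Comparison of two Heisenberg algebras}

Identify $\h$ with the linear forms vanishing on $\delta$, and also with $H^2(\Sigma)$ through the classes $D_h$ for $n=1$. Then $H^*(\Sigma)=\C\mathbf1\oplus\h$. The space
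$$\M^0=\bigoplus_n\M[\omega_0-n\delta]=\bigoplus_nH^*(\Hilb^n\Sigma)$$
is the polynomial ring in Nakajima's creation operators $\q_r(x)$, for $r>0$ and $x\in H^*(\Sigma)$. For $h\in\h$ the class $D_h$ is pulled back from $\Sym^n\Sigma$, so
\begin{equation}\label{Dh}
D_h=\sum_{r>0}D_{h,r},\qquad D_{h,r}=r\,\q_r(h)\frac{\partial}{\partial\q_r(\mathbf1)}.
\end{equation}
The next lemma is a form of the geometric Frenkel--Kac construction, proved in type $A$ by Nagao \cite{Na}.

\begin{lem}\label{heis}
There is an isomorphism of $\hat\g$-modules $\M\cong\V$ under which each monomial $\q_{r_1}(x_1)\cdots\q_{r_p}(x_p)$, with $x_a\in\h$ or $x_a=\mathbf1$, is a nonzero multiple of $x_1(-r_1)\cdots x_p(-r_p)$ applied to the highest weight vector.
\end{lem}

\begin{proof}
The decomposition theorem for the maps to $Y$ gives $\M=\bigoplus_\nu\M_\nu$, with one summand for each leaf. Lagrangian correspondences over $Y$ act through morphisms of semisimple perverse sheaves \cite[Chapter 8]{CG}, so $\hat\g$ preserves each $\M_\nu$. Put $a_\nu=\prod\q_{\nu_a}(\mathbf1)$. The decomposition theorem for the Hilbert--Chow map \cite{dCM} shows that $\M_\nu\cap\M^0=\C[\q_r(\h)]\,a_\nu$.

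We have $\M_\nu[\mu]=0$ for $n(\mu)<|\nu|$, so $a_\nu$ is a highest weight vector. Comparing dimensions of weight spaces gives $\M_\nu=\V_0\otimes a_\nu$. Sending $a_\nu$ to $\prod\mathbf1(-\nu_a)\in\mathcal F$ defines the isomorphism.

Next we compute $[\h(p),D_h]$. The operator $D_\xi$ commutes with $e_{\pm\beta}$ whenever $\beta$ is real and $\xi(\beta)=0$. For $\beta=\alpha_s$ this holds because the Hecke correspondence changes only $\mathcal V_s$. The general case follows from Theorem \ref{functors} (ii).

Fix a root $\alpha$ of $\g$, with $\mathfrak{sl}_2$-triple $e,\alpha,f$. Choose $\xi,\xi'$ with $\xi(\alpha)=\xi'(\delta)=1$ and $\xi(\delta)=\xi'(\alpha)=0$, and put $D^r=D_{\xi'}-rD_\xi$. Denote the adjoint action on $\End\,\M$ by a dot. Then
$$e(r)\cdot D^r=f(-r)\cdot D^r=0.$$
For $u\ne r$, every $D^l$ is a combination of $D^u$ and $D^r$, so $e(u)e(r)\cdot D^l=0$. Put $z=u+r-l$ and expand the identity $e(u)e(r)f(-l)\cdot D^l=0$. This gives
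$$\big(e(u)\alpha(z-u)+e(r)\alpha(z-r)+2e(z)\big)\cdot D^l=0.$$
Let $\psi_u=e(u)\alpha(z-u)\cdot D_\xi$. Since $D^l=D^u+(z-r)D_\xi$, the first term equals $(z-r)\psi_u-2e(z)\cdot D^u$, and similarly for the second. Since $D^u+D^r-D^l=D^z$, we obtain
$$(z-r)\psi_u+(z-u)\psi_r=0\qquad(u\ne r).$$
For fixed $z$, any two of the elements $\psi_u/(z-u)$, $u\neq z$, therefore add up to zero. So they all vanish.

Thus, for $p\ne0$, the operator $C^\alpha_p=[\alpha(p),D_\xi]$ commutes with all $e(u)$, and by symmetry with all $f(u)$. If $h\in\h$ is orthogonal to $\alpha$, then $D_h$ commutes with all $e(u)$ and $f(u)$. Hence $[\alpha(p),D_h]=(h,\alpha)C_p^\alpha$ for every $h\in\h$. The left side is additive in $\alpha$, and this forces $C_p^\alpha=C_p$ to be independent of $\alpha$. So $C_p$ commutes with all real root vectors. It acts on the factor $\mathcal F$, where it lowers $|\nu|$ by $p$.

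Comparing the components that lower $|\nu|$ by $r$, we see that $D_{h,r}-\frac1rh(-r)C_r$ commutes on $\M^0$ with $\h(p)$ for all $p\ne0$. This operator therefore preserves the span of the $a_\nu$. It preserves $n$ and lowers $|\nu|$, so it kills every $a_\nu$, and hence it is zero. We have proved that
$$D_{h,r}=\tfrac1r\,h(-r)C_r.$$

Finally, apply $D_{h_1,r_1}\cdots D_{h_p,r_p}$ to $a_{\nu\cup(r_1,\dots,r_p)}$. By (\ref{Dh}) the result is a nonzero multiple of $\prod\q_{r_a}(h_a)\,a_\nu$, which lies in $\M_\nu$. By the last formula it equals $\prod h_a(-r_a)\,y$ for some $y\in\mathcal F$. So $y$ is proportional to $a_\nu$.
\end{proof}

From now on we identify $\M$ with $\V$. For fractional $\kappa$, let $\T_j$ be the sum of the subspaces
$$x_1(-mr_1)\cdots x_p(-mr_p)\V,\qquad x_a\in\h\oplus\C\mathbf1,\quad r_a>0,\quad\textstyle\sum r_a\ge j.$$
For every $\kappa$ put $\T_0=\V$. These subspaces are stable under the operators $\bar w$.

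Write $H^*(\Hilb^n\Sigma)=\bigoplus_{\rho\vdash n}\M^\rho$, where $\M^\rho$ is spanned by the monomials $\prod\q_{\rho_a}(x_a)$. Lemma \ref{heis} gives
\begin{equation}\label{Tj}
\T_j[\omega_0-n\delta]=\bigoplus_{\|\rho\|\ge j}\M^\rho.
\end{equation}

\subsection{Leaves with no point at the origin}

In this section $\kappa$ is fractional.

\begin{lem}\label{unit}
Let $A$ be $H_{1,k,c}(\G_n)$ or $H_\kappa(S_n)$. Let $\Lf$ be the leaf with stabilizer $S_m^j$, and let $I$ be an ideal with $\Supp(A/I)=\Lb$. Consider the span in $K(A)$ of the modules with $\AV\subset\Lb$, modulo the span of the negligible modules. The functor $A/I\otimes^L_A-$ acts invertibly on this space.
\end{lem}

\begin{proof}
The slice algebra is $H_\kappa(S_m)^{\otimes j}$, so Lemma \ref{devis} applies by Theorem \ref{cher} (i). Let $\overline K$ be the Grothendieck group of $A/I$-modules modulo negligible ones. By part (i) of that lemma, it maps onto the space in question.

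Let $\mathcal R$ be the complexified Grothendieck ring of Harish-Chandra $A/I$-bimodules, modulo those supported on $\partial\Lf$. By part (ii), the ring $\mathcal R$ acts on $\overline K$ through the underived tensor product. By part (iii), our functor acts as the element
$$x=\sum_q(-1)^q[\Tor_q^A(A/I,A/I)]\in\mathcal R.$$
It suffices to show that $x$ is invertible.

Here $\Xi=\G_j\times\G_{n-mj}$, with $\Gamma$ trivial in the case of $S_n$. The second factor acts trivially on the slice algebra. In the first factor, $S_j$ permutes the copies of $H_\kappa(S_m)$. Each copy of $\Gamma$ acts through $SL(2,\C)$, whose Lie algebra acts on $H_\kappa(S_m)$ by inner derivations. So $U^{\otimes j}$ is an equivariant module, and the finite dimensional equivariant bimodules are the $\End(U^{\otimes j})\otimes\tau$, with $\tau$ a representation of $\Xi$.

By Theorem \ref{restr}, $\mathcal R$ is therefore a unital subalgebra of the algebra of class functions on $\Xi$. The element $x$ becomes the supercharacter of $\Tor_*^{H_\kappa(S_m)}(U^*,U)^{\otimes j}$.

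Inner derivations act trivially on $\Tor$, so $\Gamma$ does too. The Koszul resolution and Theorem \ref{cher} (i) give
$$\sum_q(-1)^q\dim\Tor_q(U^*,U)=\frac1{m!}\sum_{g\in S_m}\chi_U(g)^2\det(1-g|\C^{m-1})^2=m.$$
So $x$ takes the value $m^l$ at an element of $\Xi$ whose image in $S_j$ has $l$ cycles. A nowhere vanishing function on a finite set is invertible in every unital subalgebra that contains it.
\end{proof}

\begin{lem}\label{diag}
Let $A=H_{1,k,c}(\G_n)$, let $mj\le n$, and put $\Lf=\Lf_{n-mj,j}$. There is an ideal $I$ with $\Supp(A/I)=\Lb$ such that $A/I\otimes^L_A-$ acts on each $\M^\rho$ by a scalar $b_j(\rho)$. Moreover, $b_j(\rho)=0$ if $\|\rho\|<j$, and $b_j(\rho)\ne0$ if $\|\rho\|=j$.
\end{lem}

\begin{proof}
\emph{The ideal.} We construct it in a family, as in \cite{BL}. Let $A[z]$ be the family of algebras over the line $\zeta+zh_0$. The parameter $\kappa$ is constant on this line, so the slice algebra at $\Lf$ is $H_\kappa(S_m)^{\otimes j}[z]$. Let $B[z]$ be the image of the adjunction map
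$$A[z]\to\big(\End(U^{\otimes j})[z]\big)^\dagger.$$
The right adjoint is left exact, so $B[z]$ is torsion free over $\C[z]$. It is supported on $\Lb$, and its restriction to the slice maps onto $\End(U^{\otimes j})[z]$. Its fibre $B=A/I$ at $z=0$ therefore has support $\Lb$.

\emph{The action is diagonal.} Let $\mathcal X$ be the family $\Hilb^n\Sigma_z$, and let $\mathcal Y$ be its affinization. The Procesi bundle turns $\gr B[z]$ into a class in the $K$-theory of coherent sheaves on $\mathcal X\times_{\mathcal Y}\mathcal X$. By flatness, the derived restriction of this class to $z=0$ is the class of the kernel of $B$.

Derived restriction kills the classes supported on $z=0$. For $z\ne0$ the fibre of $\mathcal Y$ is $\Sym^n\Sigma_z$. It follows that the characteristic cycle of $B$ is supported on
$$\Hilb^n\Sigma\times_{\Sym^n\Sigma}\Hilb^n\Sigma.$$
The components of this variety act by multiples of the projectors onto the spaces $\M^\rho$ \cite{dCM}. By Lemma \ref{compat} (i), $B$ acts on $\M^\rho$ by a scalar $b_j(\rho)$.

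\emph{Reduction to type $A$.} The cycle acts by the same scalar on the top cohomology of a Hilbert--Chow fibre of type $\rho$. Take this fibre over a configuration $y\in Y_n$ of nonzero points with multiplicities $\rho$. The slice algebra at $y$ is $\underline A=\bigotimes_aH_\kappa(S_{\rho_a})$, and near $y$ the kernel of $\gr B$ is that of $\gr B_\dagger$.

The modules in category $\mathcal O$ for $\underline A$ have Lagrangian supports on the resolved slice. So the top cohomology of the fibre corresponds to the product of the Coxeter lines in $K(\underline A)$. Thus $b_j(\rho)=b(B_\dagger)$, where $b(T)$ is the scalar by which a Harish-Chandra $\underline A$-bimodule $T$ acts on this line.

\emph{The scalars.} The leaves relevant for $\underline A$ are labelled by sequences $(j_a)$, with stabilizer $\prod S_m^{j_a}$. Call such a leaf \emph{null} if $j_a>0$ for some $a$ with $m\nmid\rho_a$. By (A), we have $b(T)=0$ whenever $\Supp\,T$ is a union of closures of null leaves. All the relevant leaves in $\Supp\,B_\dagger$ have $\sum j_a\ge j$. If $\|\rho\|<j$ they are all null, so $b_j(\rho)=0$.

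Now let $\|\rho\|=j$. Exactly one of these leaves, $\Lf^0$, is not null. It has $j_a=\rho_a/m$ when $m\mid\rho_a$, and $j_a=0$ otherwise. It is open in $\Supp\,B_\dagger$. For $m\mid\rho_a$, let $B_a$ be the quotient of $H_\kappa(S_{\rho_a})$ by the annihilator of a module as in (B). For the other $a$, let $B_a=H_\kappa(S_{\rho_a})$.

The bimodules $B_\dagger$ and $\bigotimes B_a$ are both quotients of $\underline A$, and both restrict to $\End(U^{\otimes j})$ at $\Lf^0$. So the kernels of their maps to their largest common quotient are supported on closures of null leaves. Hence $b_j(\rho)=\prod b(B_a)$. If $m\nmid\rho_a$, then $b(B_a)=1$. If $m\mid\rho_a$, apply Lemma \ref{unit} to $B_a$. There are no nonzero negligible modules in this case, and by (B) the space in that lemma contains the Coxeter line. So $b(B_a)\ne0$.
\end{proof}

\begin{prop}\label{noorigin}
If $i+mj=n(\mu)$, then
$$\T_j[\mu]\subset\F_{i,j}[\mu]\subset\T_j[\mu]+\F_{i,j}^-[\mu].$$
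\end{prop}

\begin{proof}
We may take $\mu=\omega_0-n\delta$. Let $\|\rho\|=j'\ge j$. Since $b_{j'}(\rho)\neq0$, we have $\M^\rho\subset\F_{n-mj',j'}\subset\F_{i,j}$. With (\ref{Tj}), this is the first inclusion.

By Lemma \ref{unit}, $\F_{i,j}[\mu]$ is contained in the sum of $\F^-_{i,j}[\mu]$ and the image of $A/I\otimes^L_A-$. By Lemma \ref{diag} and (\ref{Tj}), this image lies in $\T_j[\mu]$.
\end{proof}

If $\kappa$ is not fractional, then $j=0$ and Proposition \ref{noorigin} holds trivially.

\subsection{End of the proof}

Put
$$\mathbf G_{i,j}=\bigoplus_{n(\mu)=i+mj}\T_j[\mu],\qquad\mathbf U_{i,j}=\sum_{(i',j')\preceq(i,j)}U(\ag')\,\mathbf G_{i',j'}.$$

We first show that $\F_{i,j}=\mathbf U_{i,j}$. Since $\F_{i,j}$ is an $\ag'$-module, Proposition \ref{noorigin} gives $\mathbf U_{i,j}\subset\F_{i,j}$. We prove $\F_{i,j}[\mu]\subset\mathbf U_{i,j}$ by induction on $n(\mu)$, and for fixed $n(\mu)$ by induction along $\preceq$. There are three cases.
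\begin{itemize}
\item If $i+mj>n(\mu)$, then $\F_{i,j}[\mu]=\F^-_{i,j}[\mu]$.
\item If $i+mj=n(\mu)$, apply Proposition \ref{noorigin}.
\item If $i+mj<n(\mu)$, apply Proposition \ref{origin}, noting that
$$n(\mu+\beta)=n(\mu)-(\mu,\beta)-1<n(\mu).$$
\end{itemize}

It remains to show that $\mathbf U_{i,j}=\bigoplus_{(i',j')\preceq(i,j)}\V_{i',j'}$. The space $\V_{i,j}$ is generated under $\ag'$ by the vectors $px$, where $x$ is an $\ag$-highest vector of weight $\eta$ with $n(\eta)=i$, and $p$ has degree $j$ in the $\mathfrak z(-mr)$. These vectors lie in $\mathbf G_{i,j}$. This gives the inclusion $\supset$.

For the other inclusion, note that every weight $\mu$ of an integrable $(\ag'+\hat\h)$-module with highest weight $\eta$ has $n(\mu)\ge n(\eta)$. Indeed, we may conjugate $\mu$ to be dominant for $\ag'$, and then $(\eta+\mu,\eta-\mu)\ge0$. Consequently,
\begin{equation}\label{bound}
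\V_{i',j'}[\mu]\ne0\quad\Longrightarrow\quad i'+mj'\le n(\mu).
\end{equation}

A vector of $\mathbf G_{i,j}$ has weights with $n=i+mj$. By (\ref{bound}), its components in the spaces $\V_{i',j'}$ vanish unless $i'+mj'\le i+mj$. By the definition of $\T_j$, it is also a sum of vectors $ux$, with $u\in U(\ag)$ and $x$ of a weight $\mu'$ such that $n(\mu')\le i$. By (\ref{bound}) the components of $x$ have $i'\le i$, and $\ag$ preserves the index $i'$. So $\mathbf G_{i,j}$ lies in $\bigoplus_{(i',j')\preceq(i,j)}\V_{i',j'}$. This sum is an $\ag'$-module, which gives the inclusion $\subset$.

Together with (\ref{transport}), this proves part (i) of Theorem \ref{main}. Part (ii) follows, because $F_d=\sum_{i+j\le d}F_{i,j}$ and because $(i',j')\preceq(i,j)$ implies $i'+j'\le i+j$. \qed

\end{document}
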